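\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.2cm,top=2.5cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}

\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\Sp{\mathbb S}
\newcommand\G{\mathcal G}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pq}{pq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{Corollary}{Corollary}[section]

\begin{document}

\title{The exact bound for circumscribed parallelepipeds in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
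\maketitle

\begin{abstract}
Let $K\subset\R^n$ be a centrally symmetric convex body and let $\kappa_n$ be the volume of the Euclidean unit ball. We prove that, if $n$ is large enough, then $K$ lies in a parallelepiped $P$ with $\Vol(P)\leq \frac{2^n}{\kappa_n}\Vol(K)$, and that only for ellipsoids no smaller parallelepiped exists. This solves in high dimensions a problem studied by Dvoretzky and Rogers and by Pe{\l}czy\'nski and Szarek. The earlier bounds were larger by a factor exponential in $n$.

It follows that Gromov's mass$^*$ dominates the Hausdorff measure in every normed space of large dimension. We also obtain a sharp lower bound for the largest cross-polytope inscribed in a symmetric body in terms of its minimal mean width.
\end{abstract}

\section*{Organisation of the paper}

Section 1 contains the problem, its history and our results. In Section 2 we reduce everything to one inequality for determinants and describe its proof, which occupies Sections 3--8.

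\tableofcontents

\section{Introduction}

Throughout the paper a \emph{body} is a compact convex set $K=-K$ with non-empty interior. We write $K^\circ$ for its polar and $h_K$ for its support function. The Euclidean unit ball of $\R^n$ is $B^n$, and $\kappa_n=\Vol(B^n)$.

\begin{definition}
The parallelepiped quotient of a body $K\subset\R^n$ is
$$
\pq(K)=\min\left\{\frac{\Vol(P)}{\Vol(K)}\ :\ P\supset K\text{ is a parallelepiped}\right\}.
$$
\end{definition}

This quantity is a linear invariant, and Hadamard's inequality gives $\pq(B^n)=2^n/\kappa_n$. The following question goes back to Dvoretzky and Rogers \cite{DR}. It is the subject of the paper \cite{PS} by Pe{\l}czy\'nski and Szarek.

\begin{problem}\label{problem}
Find the maximum of $\pq(K)$ over all bodies $K\subset\R^n$.
\end{problem}

In the plane the answer is $\frac43$, attained by the regular hexagon (see \cite{Babenko,PS}). In $\R^3$ the rhombic dodecahedron has $\pq=2>\frac6\pi$. So in these two dimensions the ball is not extremal.

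The classical upper bounds use John's decomposition of the identity. One selects $n$ contact points with a large determinant, and the Cauchy--Binet formula shows that such a selection exists (see also \cite{FNZ,GMS}).

\begin{proposition}[Pe{\l}czy\'nski--Szarek, \cite{PS}]
Let $k=n(n+1)/2$. Every body $K\subset\R^n$ satisfies
$$
\pq(K)\leq \binom kn^{1/2}\left(\frac nk\right)^{n/2}\frac{2^n}{\kappa_n}=e^{n/2+o(n)}\,\frac{2^n}{\kappa_n}.
$$
\end{proposition}

This improves the bound of \cite{DR} by a bounded factor. The method cannot remove the factor $e^{n/2}$, because there are decompositions of the identity for which the Cauchy--Binet estimate has the correct exponential order \cite{PS,Zhang}. A slightly better bound comes from the symmetric Mahler inequality, announced in 2026 (see \cite{LX}). Combined with Macbeath's symmetrisation argument \cite{Macbeath}, it replaces $e^{n/2}$ by $(\pi/2)^n$. We know of no stronger estimate, so even the exponential rate in Problem~\ref{problem} seems to have been open. We give the exact answer in all large dimensions.

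\begin{theorem}\label{main-th}
There is $n_0$ such that for every $n\geq n_0$ and every body $K\subset\R^n$
$$
\pq(K)\leq\frac{2^n}{\kappa_n}.
$$
Equality holds if and only if $K$ is an ellipsoid.
\end{theorem}

The examples above show that $n_0\geq4$. We have not tried to estimate $n_0$ from above, and the exact maximum for $3\leq n<n_0$ remains unknown. Up to a constant factor, however, the answer is the same in all dimensions.

\begin{Corollary}\label{all-n}
There is an absolute constant $C$ such that $\pq(K)\leq C\,2^n/\kappa_n$ for all $n$ and all bodies $K\subset\R^n$. Moreover, $\max_K\pq(K)^{1/n}\sim\sqrt{2n/(\pi e)}$ as $n\to\infty$.
\end{Corollary}

Theorem~\ref{main-th} has a meaning in metric geometry. Consider the normed space with unit ball $K$. Its $n$-dimensional Hausdorff measure is the Haar measure that gives $K$ the value $\kappa_n$. Gromov's mass$^*$ is the Haar measure that gives a smallest parallelepiped around $K$ the value $2^n$ (see \cite{AT}). The ratio of mass$^*$ to the Hausdorff measure is the \emph{area factor}. It enters the formula for the mass of a rectifiable metric current, and in \cite[Section 9]{AK} it is bounded from below by $n^{-n/2}$.

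\begin{Corollary}\label{mass}
For $n\geq n_0$ the area factor of an $n$-dimensional normed space is at least $1$, with equality only for Euclidean spaces.
\end{Corollary}

The proof gives a stronger inequality for the polar body. Let $M(L)$ denote the average of $h_L$ over the unit sphere, that is, half of the mean width of $L$.

\begin{theorem}\label{cross}
For $n\geq n_0$ every body $L\subset\R^n$ contains a cross-polytope of volume at least
$$
\frac{2^n}{n!}\ \min_{T\in SL(n)}M(TL)^n .
$$
If $L$ is not an ellipsoid, then it contains a strictly larger one.
\end{theorem}

Macbeath's argument gives the same statement with $\Vol(L)/\kappa_n$ in place of the minimum. By Urysohn's inequality Theorem~\ref{cross} is stronger.

A closely related determinant problem appears in Aliev's solution \cite{Aliev} of the reverse isodiametric problem in $\R^3$. He reduces a volume estimate to finding a large determinant in a decomposition of the identity. Then he singles out one vector, projects along it, and uses the relations between the remaining minors to beat the Cauchy--Binet average. We also seek a large determinant and project along one vector at a time. Since contact points are not sufficient, we work with the continuous decomposition of the identity given by the minimal mean width position of Giannopoulos and Milman \cite{GM}. The minors are then controlled by the spherical Radon transform. Its contraction properties were used in high dimensions by Klartag and Regev \cite{KR}, and for bodies close to the ball in \cite{ANRY}.

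\section{The scheme of the proof}

The dimension changes during the proof, so we denote it by $m$. Let $\Sp$ be the unit sphere of $\R^m$, and let $\E$ be the average over a uniformly distributed point of $\Sp$. For a body $L\subset\R^m$ put
$$
D(L)=\max_{x_1,\dots,x_m\in L}|\det(x_1,\dots,x_m)|.
$$

\begin{definition}
A field in $L$ is an odd Borel map $y:\Sp\to L$. Its linear part is the matrix $A(y)=m\,\E\, y(u)u^T$. The field is normalised if $A(y)$ is the identity matrix $I$. We set
$$
W(L)=\sup_y|\det A(y)|,\qquad \ell(L)=\log\frac{W(L)}{D(L)},
$$
and call $\ell(L)$ the loss of $L$.
\end{definition}

Under a linear bijection $T$ both $D$ and $W$ are multiplied by $|\det T|$, so the loss is a linear invariant. Lemma~\ref{position} will show that
\begin{equation}\label{WM}
W(L)=\min_{T\in SL(m)}M(TL)^m .
\end{equation}
In particular, ellipsoids have zero loss. Everything follows from the next statement.

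\begin{proposition}\label{key}
There is $n_0$ such that $\ell(L)<0$ for every body $L$ of dimension at least $n_0$ which is not an ellipsoid.
\end{proposition}

We prove it by projecting $L$ along its own vectors, one dimension at a time. In low dimensions the loss can be positive, so it is not enough to show that projections do not decrease it. We show that a positive loss grows so quickly that it exceeds its own universal upper bound.

Put $L$ in the position realising \eqref{WM}, scale it so that $M(L)=1$, and let $\delta=\E|h_L-1|$. The steps are as follows.

\begin{enumerate}
\item If $L$ contains a long vector, we project along it and the loss increases. This is Proposition~\ref{long}.
\item If $L$ has no long vector and $0<\delta<m^{-50}$, then the loss is negative. This is Proposition~\ref{round}.
\item In the remaining case we project along a suitable vector $\nabla h_L(\theta)$. The loss increases by a large multiple of $\eps/m$, where $\eps=\E|\nabla h_L(u)-u|^2$. This is Proposition~\ref{gain}.
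\item The loss is at most a constant, and also at most a constant times $\eps$. These are Propositions~\ref{bounded} and~\ref{linear}.
\end{enumerate}

The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. Constants with a subscript are fixed.

\begin{proof}[Proof of Theorems~\ref{main-th}, \ref{cross} and Corollaries~\ref{all-n}, \ref{mass}]
The cross-polytope with vertices $\pm x_i$ has volume $\frac{2^n}{n!}|\det(x_1,\dots,x_n)|$. So Theorem~\ref{cross} is Proposition~\ref{key} combined with \eqref{WM}.

Now let $L=K^\circ$. A smallest parallelepiped containing $K$ can be taken in the form $\{z:|\langle z,x_i\rangle|\leq1,\ i\leq n\}$ with $x_i\in L$. Hence $\pq(K)=2^n/(D(L)\Vol(K))$. We may assume that $T=I$ is optimal in \eqref{WM}. Polar coordinates and Jensen's inequality give
$$
\Vol(K)=\kappa_n\,\E h_L^{-n}\geq\kappa_nM(L)^{-n}=\kappa_n/W(L).
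$$
Thus $\pq(K)\leq e^{\ell(L)}2^n/\kappa_n$, and Theorem~\ref{main-th} follows.

For $n<n_0$ the quotient is bounded by John's theorem. Together with Stirling's formula this gives Corollary~\ref{all-n}. The area factor equals $2^n/(\kappa_n\pq(K))$, which gives Corollary~\ref{mass}.
\end{proof}

\section{Preliminary calculations}

\begin{notation}
Functions on $\Sp$ may take values in vectors or matrices. For matrices, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ are the Hilbert--Schmidt norm and product. We write $\|F\|_p=(\E|F|^p)^{1/p}$, and $F_l$ for the component of $F$ in the spherical harmonics of degree $l$. The Radon transform $RF(\theta)$ is the average of $F$ over $\Sp\cap\theta^\perp$. When $\theta$ and $u$ both occur under $\E$, they form a uniformly distributed orthonormal pair. Finally, $P=I-\theta\theta^T$, and $\nabla g$ is the gradient of the $1$-homogeneous extension of $g$.
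\end{notation}

We use the following known facts for $m\geq4$. See \cite{Groemer} for the background on spherical harmonics.

\begin{itemize}
\item[(F1)] The operator $R$ is self-adjoint and vanishes on odd functions. On harmonics of even degree $l$ it is the multiplication by
$$
r_l=(-1)^{l/2}\frac{1\cdot3\cdots(l-1)}{(m-1)(m+1)\cdots(m+l-3)},
$$
and $|r_l|$ decreases with $l$. In particular, for even $F$ and $G$,
\begin{equation}\label{decor}
\big|\E\langle G(\theta),F(u)\rangle-\langle\E G,\E F\rangle\big|\leq\frac{\|G_2\|_2\|F_2\|_2}{m-1}+\frac{3\|G\|_2\|F\|_2}{m^2-1}.
\end{equation}

\item[(F2)] We have $\|F_l\|_2\leq m^{l/2}\|F\|_1$, since the space of harmonics of degree $l$ has dimension at most $m^l$. For $1<p\leq2$ we also have $\|F_l\|_2\leq(p-1)^{-l/2}\|F\|_p$. This is the hypercontractivity of the Poisson semigroup \cite{Beckner}. It extends to vector-valued functions by duality and Minkowski's inequality.

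\item[(F3)] Let $Y$ be a harmonic polynomial, homogeneous of degree $l$. On $\Sp$ the function $u_jY$ has components only of degrees $l\pm1$, and the lower one is $\partial_jY/(m+2l-2)$. Also $\sum_j\|\partial_jY\|_2^2=l(m+2l-2)\|Y\|_2^2$. Hence, if $N:\Sp\to\R^m$ is odd and $\E Nu^T=0$, then
$$
\|(Nu^T)_2\|_2^2\leq\tfrac3m\|N\|_2^2.
$$

\item[(F4)] For a Lipschitz function $g$ we have $\|\nabla g\|_2^2=\sum_l(1+l(l+m-2))\|g_l\|_2^2$, and $\nabla g_l$ has components only of degrees $l\pm1$.

\item[(F5)] We have $\|R^2g\|_2\leq2\|g\|_1$. Indeed, $R^2$ has the kernel $c_m(1-\langle u,u'\rangle^2)^{-1/2}$ with $c_m\leq1$, and the mean of $(1-\langle u,u'\rangle^2)^{-1}$ is $\frac{m-2}{m-3}$.

\item[(F6)] Let $u_1,\dots,u_m$ be a uniformly distributed orthonormal basis and let $F\geq0$ be even. Then $\E\prod_{i\in J}F(u_i)\leq\|F\|_2^{|J|}$ for every set of indices $J$. This is a case of the Brascamp--Lieb inequality on $SO(m)$ from \cite{BCLM}, and it holds for all $m\geq2$.
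\end{itemize}

We also use the moments of a uniform point $u$ of the sphere in $\R^k$:
$$
\E\langle x,u\rangle^2=\frac{|x|^2}{k},\qquad \E\langle x,u\rangle^4\leq\frac{3|x|^4}{k^2},\qquad \E\langle Hu,u\rangle^2\leq\frac{2|H|^2+(\tr H)^2}{k^2}.
$$
They imply that $|\E Fu^T|=\|F_1\|_2/\sqrt m$ for a vector-valued $F$, and that
\begin{equation}\label{fuu}
|\E f\,uu^T|\leq\sqrt2\,\|f\|_2/m\qquad\text{for a scalar $f$ with }\E f=0 .
\end{equation}

\begin{definition}
A body $L$ is in standard position if $1=M(L)\leq M(TL)$ for all $T\in SL(m)$. Its gradient field is $y=\nabla h_L$, extended by zero to the null set where $h_L$ is not differentiable.
\end{definition}

The first-order condition in the next lemma is due to Giannopoulos and Milman \cite{GM}.

\begin{lemma}\label{position}
Every body has a linear image $L$ in standard position. The gradient field of $L$ is normalised, the function $h_L-1$ has components only of even degrees $l\geq4$, and $W(L)=1$. Consequently, \eqref{WM} holds.
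\end{lemma}

\begin{proof}
The minimum exists because $M(TL)\to\infty$ as $|T|\to\infty$. Let $h=h_L$. Differentiating $\E h(e^{tX}u)$ at $t=0$, we get $\E\langle\nabla h(u),Xu\rangle=0$ for every traceless $X$. So $A(\nabla h)$ is a multiple of $I$. Its trace is $m\,\E h=m$, hence $A(\nabla h)=I$. The divergence theorem gives
$$
(m+1)\,\E\,h\,uu^T=(\E h)I+\E\,\nabla h\,u^T.
$$
The right-hand side is a multiple of $I$, so $h_2=0$.

For any field $y$ choose an orthogonal matrix $O$ such that $A(y)O$ is positive semidefinite. We have $A(y)O=A(y\circ O)$, and the trace of this matrix is $m\,\E\langle y(Ou),u\rangle\leq m$. By the AM--GM inequality $|\det A(y)|\leq1$.
\end{proof}

\begin{notation}
For a normalised field $y$ we put
$$
N(u)=y(u)-u,\quad f(u)=\langle N(u),u\rangle,\quad \eps=\|N\|_2^2,\quad v=\|f\|_2^2,\quad\rho=v+\frac\eps m,
$$
$$
\Delta=(m-1)R(Nu^T),\qquad a(\theta)=\Delta(\theta)^T\theta,\qquad\tau=\tr\Delta=(m-1)Rf,
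$$
$$
Q(\theta)=I+N(\theta)\theta^T+\Delta(\theta).
$$
\end{notation}

Note that $\E Nu^T=0$, $\E f=0$ and $\Delta(\theta)\theta=0$. With respect to the splitting $\R\theta\oplus\theta^\perp$,
\begin{equation}\label{block}
Q=\begin{pmatrix}1+f&a^T\\ p&I+Z\end{pmatrix},\qquad p=PN(\theta),\quad Z=P\Delta,\quad \tr Z=\tau .
\end{equation}
If $|Z|\leq\frac12$, then
\begin{equation}\label{schur}
\det Q=\det(I+Z)\,\big(1+f-a^T(I+Z)^{-1}p\big),\qquad \log\det(I+Z)\geq\tau-|Z|^2 .
\end{equation}

For the gradient field of a body in standard position we have $f=h_L-1$ and $N=\nabla f$, so (F4) gives $v\leq\eps/m$.

The next lemma describes the projection along $y(\theta)$. The projected field is restricted to $\theta^\perp$, which is a uniformly distributed hyperplane, rather than to $y(\theta)^\perp$.

\begin{lemma}\label{step}
Let $y$ be a normalised field in $L$ and let $\det Q(\theta)\neq0$. Put $\Pi=PQ(\theta)^{-1}$ and $L_\theta=\Pi L\subset\theta^\perp$. Then the restriction $y_\theta$ of $\Pi y$ to $\Sp\cap\theta^\perp$ is a normalised field in $L_\theta$, and
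$$
D(L)\geq|\det Q(\theta)|\,D(L_\theta).
$$
If $L$ is in standard position, then $\ell(L_\theta)\geq\ell(L)+\log|\det Q(\theta)|$.
\end{lemma}

\begin{proof}
We have $Q\theta=y(\theta)$ and $QP=(m-1)R(yu^T)(\theta)$. So the linear part of $y_\theta$ is $\Pi QP=P$, the identity of $\theta^\perp$. The body $Q^{-1}L$ contains the unit vector $\theta$, and its projection onto $\theta^\perp$ is $L_\theta$. Hence $D(Q^{-1}L)\geq D(L_\theta)$. The last claim follows from $W(L_\theta)\geq1=W(L)$.
\end{proof}

\begin{lemma}\label{moments}
Let $N:\Sp\to\R^m$ be any bounded odd map with $\E Nu^T=0$, and define $f,\eps,v,\rho,\Delta,a,\tau$ as above. Then $\E\Delta=0$, $\E\tau=0$ and
$$
\|\Delta\|_2^2\leq C\eps/m,\qquad\|\tau\|_2^2\leq v,\qquad\|a\|_2^2\leq C\rho/m .
$$
\end{lemma}

\begin{proof}
Let $\Phi=Nu^T$. By (F1), $\Delta=-\Phi_2+\Delta'$ with $\|\Delta'\|_2\leq3\sqrt\eps/m$, and by (F3), $\|\Phi_2\|_2^2\leq3\eps/m$. This proves the claims about $\Delta$. The claims about $\tau$ follow from (F1).

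The function $a$ is odd. Write $a=a_1+a'$, where $a'$ has degrees at least $3$. Applying (F3) to $a'$, we obtain
$$
\|a'\|_2^2=\E\langle\Delta(\theta),\theta a'(\theta)^T\rangle\leq\Big(\|\Phi_2\|_2\sqrt{3/m}+\|\Delta'\|_2\Big)\|a'\|_2\leq\frac{6\sqrt\eps}{m}\|a'\|_2 .
$$
For the linear part we average over $\theta$ first:
$$
\E\,a\theta^T=(m-1)\,\E\,u\langle N(u),\theta\rangle\theta^T=\E\,u\,(N-fu)^T=-\E f\,uu^T .
$$
By \eqref{fuu}, $\|a_1\|_2^2\leq2v/m$.
\end{proof}

The last lemma of this section says that a convex function with a large gradient must take large values.

\begin{lemma}\label{push}
Let $m\geq34$, let $L\subset2B^m$ be in standard position, and consider its gradient field. For $0<s\leq\frac1{10}$ and $t\geq0$,
$$
\frac{s\eps}{8}\leq t+e^{4sm}\,\E(f-t)_+ .
$$
In particular, $\eps\leq Cm\delta$, where $\delta=\E|f|$.
\end{lemma}

\begin{proof}
Let $h=h_L$ and $\Psi(x)=x+sh(x)\nabla h(x)$. The map $h\nabla h$ is the gradient of the convex function $h^2/2$, so $|\Psi(x)-\Psi(x')|\geq|x-x'|$. Thus $\Psi$ does not decrease Lebesgue measure. It is $1$-homogeneous, and $|\Psi(x)|\leq(1+4s)|x|$. Comparing volumes of cones, we see that the distribution of $\psi(u)=\Psi(u)/|\Psi(u)|$ has density at most $(1+4s)^m$ on $\Sp$. Therefore
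$$
\E f(\psi(u))\leq t+e^{4sm}\,\E(f-t)_+ .
$$

Write $\nabla h(u)=hu+z$ with $z\perp u$, and put $\alpha=s/(1+sh^2)$. Since $h\leq2$ and $|z|\leq2$,
$$
h(\psi(u))\geq\langle\nabla h(u),\psi(u)\rangle=h\,\frac{1+\alpha|z|^2}{\sqrt{1+\alpha^2h^2|z|^2}}\geq h\Big(1+\frac s2|z|^2\Big).
$$
We have $\E|z|^2=\eps-v$, and the set $\{h<\frac12\}$ has measure at most $4v$. So $\E h|z|^2\geq\frac12(\eps-17v)\geq\eps/4$, and $\E f(\psi(u))\geq s\eps/8$. For the last claim take $s=1/m$ and $t=0$.
\end{proof}

\section{The case of a long vector}

\begin{proposition}\label{long}
Let $m\geq2$ and let $L$ carry a normalised field. Let $z\in L\setminus\{0\}$, and let $L'$ be the orthogonal projection of $L$ onto $z^\perp$. Then
$$
\log D(L)\geq\log|z|-\tfrac12-\ell(L').
$$
In particular, if $L$ is in standard position and $|z|\geq2$, then $\ell(L')\geq\ell(L)+\frac16$.
\end{proposition}

\begin{proof}
Since $D(L)\geq|z|D(L')$, we only need $W(L')\geq e^{-1/2}$. Let $\pi$ be the projection onto $z^\perp$. For uniform $u$ write $\pi u=rw$ with $r=|\pi u|$. Then $w$ is uniform on the sphere of $z^\perp$ and independent of $r$. For a normalised field $y$ in $L$ put
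$$
y'(w)=\frac{\E\,(r\,\pi y(u)\mid w)}{\E r}.
$$
By convexity this is a field in $L'$. Its linear part is $\frac{m-1}{m\,\E r}$ times the identity. As $\E r\leq\sqrt{1-1/m}$, we get $W(L')\geq(1-1/m)^{(m-1)/2}\geq e^{-1/2}$.
\end{proof}

\section{The case \texorpdfstring{$\delta<m^{-50}$}{of small deviation}}

Here we expand the whole determinant. Let $u_1,\dots,u_m$ be a uniformly distributed orthonormal basis, let $y$ be a normalised field, and put $\xi_{ij}=\langle u_i,N(u_j)\rangle$. Then $D(L)\geq|\det(I+\xi)|$ and
\begin{equation}\label{expand}
\det(I+\xi)=1+\sum_if(u_i)+\sum_{|J|\geq2}\det\xi_J,\qquad \E|\det\xi_J|\leq\eps^{|J|/2}.
\end{equation}
Here $\xi_J$ are the principal submatrices, and the estimate follows from Hadamard's inequality and (F6).

\begin{lemma}\label{pair}
Let $g$ be an even Lipschitz function on $\Sp$, and let
$$
\mu_g(\theta,u)=g(\theta)g(u)-\langle\theta,\nabla g(u)\rangle\langle u,\nabla g(\theta)\rangle .
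$$
If $|\varphi|\leq2$, then
$$
|\E\,\varphi(\theta)\mu_g(\theta,u)|\leq C\|\nabla g\|_2\big(m^7\|g\|_1+m^{-6}\|\nabla g\|_2\big).
$$
\end{lemma}

\begin{proof}
Put $\Phi=\nabla g\,u^T$. Then $\mu_g(\theta,u)=g(\theta)g(u)-\langle\Phi(\theta)^T,\Phi(u)\rangle$. So the left-hand side is at most $2\|\nabla g\|_2(\|Rg\|_2+\|R\Phi\|_2)$.

Split $g=g'+g''$, where $g'$ has degrees at most $12$ and $g''$ has degrees at least $14$. By (F2) and (F4), $\|g'\|_2\leq\|\nabla g'\|_2\leq Cm^7\|g\|_1$. Both $g''$ and $\nabla g''u^T$ have degrees at least $12$, and there $|r_l|\leq Cm^{-6}$.
\end{proof}

\begin{proposition}\label{round}
Let $m$ be large enough, and let $L\subset2B^m$ be in standard position. If $0<\delta<m^{-50}$, then $\ell(L)<0$.
\end{proposition}

\begin{proof}
Use the gradient field. Then $|f|\leq1$, so $v\leq\delta$. By Lemma~\ref{push}, $\eps\leq Cm\delta$. Put
$$
F=f+(m-1)Rf,\qquad\varphi=1+\operatorname{sign}F\geq0 .
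$$
We show that $\E\,\varphi(u_1)(\det(I+\xi)-1)>0$. This gives $D(L)>1=W(L)$.

\textbf{The linear terms.} They contribute $\E\varphi F=\|F\|_1$. Let $T=(m-1)R$. The function $f$ has degrees at least $4$, where the eigenvalues of $T$ are at most $\frac12$ in absolute value. Hence, by (F5),
$$
\|T^2f\|_2\leq2\|T^2F\|_2\leq4m^2\|F\|_1 .
$$
Since $f=F-TF+T^2f$, we conclude that $\|F\|_1\geq c\,\delta/m^2$.

\textbf{The minors of order two.} They are equal to $\mu_f(u_i,u_j)$. If $i=1$, we apply Lemma~\ref{pair} directly. If $i,j\geq2$, we condition on $u_1$ and apply it to the restriction of $f$ to $u_1^\perp$. For almost every $u_1$ the gradient of this restriction is the projection of $N$. After averaging over $u_1$ with the Cauchy--Schwarz inequality, both cases give
$$
|\E\,\varphi(u_1)\mu_f(u_i,u_j)|\leq C\big(m^7\sqrt\eps\ \|R|f|\|_2+m^{-6}\eps\big).
$$
In the first case we used $\delta\leq\|R|f|\|_2$. By (F5),
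$$
\|R|f|\|_2^2=\E\,|f|\,R^2|f|\leq2\sqrt v\,\delta\leq2\delta^{3/2}.
$$
So these minors contribute in total at most $C(m^{9.5}\delta^{5/4}+m^{-3}\delta)\leq Cm^{-3}\delta$ in absolute value.

\textbf{The remaining minors.} By \eqref{expand} they contribute at most
$$
2\sum_{k\geq3}(m\sqrt\eps)^k\leq Cm^{4.5}\delta^{3/2}\leq Cm^{-3}\delta.
$$

For large $m$ the linear terms dominate.
\end{proof}

\section{The case \texorpdfstring{$\delta\geq m^{-50}$}{of large deviation}}

\begin{proposition}\label{gain}
For every $\Lambda\geq1$ there is $m(\Lambda)$ with the following property. Let $m\geq m(\Lambda)$, let $L\subset2B^m$ be in standard position, and let $\delta\geq m^{-50}$. Then, for the gradient field, there is $\theta$ such that
$$
\log|\det Q(\theta)|\geq\max\Big(\frac\delta{16},\frac{\Lambda\eps}m\Big).
$$
\end{proposition}

\begin{proof}
Put $\gamma=|\tau|+|a|+|\Delta|^2$. We claim that
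\begin{equation}\label{pointwise}
|\det Q(\theta)|\geq1+f(\theta)-C\gamma(\theta).
\end{equation}
If $\gamma(\theta)$ is below a small constant, this follows from \eqref{schur}, because $|p|\leq3$ and $0\leq1+f\leq2$. Otherwise the right-hand side is negative once $C$ is large.

Next we estimate $\E\gamma$. Split $f=f'+f''$, where $f'$ has degrees from $4$ to $104$ and $f''$ has degrees at least $106$. The quantities $\Delta,a,\tau$ are linear in $N=\nabla f'+\nabla f''$, so we treat the two parts separately.

By (F1), (F3) and (F4), the contribution of $f''$ to each of the three quantities has $L^2$ norm at most $Cm^{-51}\leq C\delta/m$.

For $f'$ we use (F2) with exponent $500/499$, together with $|f|\leq1$:
$$
\|f'\|_2\leq C\delta^{499/500}\leq Cm^{0.1}\delta .
$$
Also $\|\nabla f'\|_2^2\leq Cm\|f'\|_2^2$. By Lemma~\ref{moments}, the contributions of $f'$ to $\Delta$ and $a$ have $L^2$ norms at most $C\|f'\|_2$ and $C\|f'\|_2/\sqrt m$. By (F1), its contribution to $\tau$ has norm at most $3\|f'\|_2/m$.

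Finally, $\delta^2\leq v\leq\eps/m\leq C/m$. Altogether,
$$
\E\gamma\leq C\big(m^{-0.4}\delta+m^{0.2}\delta^2\big)\leq Cm^{-0.3}\delta .
$$

Let $t=\sup_\theta|\det Q(\theta)|-1$. By \eqref{pointwise},
$$
\E(f-t)_+\leq Cm^{-0.3}\delta .
$$
Since $\E f_+=\delta/2$, this forces $t\geq\delta/4$ for large $m$. Lemma~\ref{push} with $s=64\Lambda/m$ now gives
$$
\frac{8\Lambda\eps}m\leq t+Ce^{256\Lambda}m^{-0.3}\delta\leq2t ,
$$
provided that $m$ is large in terms of $\Lambda$. So the number $x=\max(\delta/8,\,2\Lambda\eps/m)$ satisfies $x\leq t/2$, and $x\leq1$ for large $m$. Choose $\theta$ with $|\det Q(\theta)|\geq1+x$ and use $\log(1+x)\geq x/2$.
\end{proof}

\section{Upper bounds for the loss}

\begin{proposition}\label{bounded}
There is an absolute constant $C_0\geq1$ such that $\ell(L)\leq C_0$ for every body of every dimension.
\end{proposition}

\begin{proof}
By John's theorem and \eqref{WM}, the loss is bounded in each fixed dimension. Let $m$ be large and let $L$ be in standard position. If $L\subset2B^m$ and $\delta<m^{-50}$, then $\ell(L)\leq0$, by Proposition~\ref{round} or because $L$ is a ball. In the other cases Proposition~\ref{long}, or Proposition~\ref{gain} with Lemma~\ref{step}, gives a body of dimension $m-1$ whose loss is at least $\ell(L)$. Induction completes the proof.
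\end{proof}

The second bound needs more work. We have to follow one field through all dimensions, and its projections are no longer gradient fields. So we prove the bound for arbitrary normalised fields, keeping track of both $\eps$ and $v$.

Put $b=e^{C_0+1/2}$. The next lemma shows that both quantities behave well under a random projection. We write $\eps_\theta$ and $v_\theta$ for their values on the field $y_\theta$ of Lemma~\ref{step}.

\begin{lemma}\label{random}
Let $m\geq4$, and let $y$ be a normalised field with $|y|\leq b$ and $m\rho\leq1$. Put $\omega=m^{-1/2}+(m\rho)^{1/4}$. There is a set $\G\subset\Sp$ of measure at least $1-C\rho$, on which $\det Q>0$, such that
\begin{align}
\E\,1_\G\log\det Q&\geq-C\rho,\label{one}\\
\E\,1_\G\,\eps_\theta&\leq\eps-\frac\eps m+\frac v{m-1}+C\omega\rho,\label{two}\\
\E\,1_\G\,v_\theta&\leq v+\frac v{4m}+\frac{C_1\eps}{m^2}+\frac{C\omega\rho}m.\label{three}
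\end{align}
Here $C$ and $C_1$ are absolute constants.
\end{lemma}

\begin{proof}
We shall often use that $|N|\leq b+1$ and $\eps\leq m\rho\leq\omega^4$. Let
$$
q=|f|+|\tau|+|\Delta|,\qquad \G=\Big\{\theta:\ q(\theta)\leq\frac1{10(b+1)}\Big\}.
$$
By Lemma~\ref{moments}, $\E q^2\leq C\rho$. So the complement of $\G$ has measure at most $C\rho$. Off $\G$ we have $1\leq Cq\leq Cq^2$.

\textbf{Proof of \eqref{one}.} On $\G$, formula \eqref{schur} gives $\det Q>0$ and
$$
\log\det Q\geq f+\tau-C(q^2+|a||N|).
$$
Since $\E(f+\tau)=0$, we have $|\E1_\G(f+\tau)|\leq C\,\E q^2$. By Lemma~\ref{moments}, $\E|a||N|\leq C\sqrt{\rho\eps/m}\leq C\rho$.

\textbf{The map $\Pi$.} For $\theta\in\G$ we invert the block matrix \eqref{block} and get $\Pi=P+G$, where
$$
G=H-w\theta^T,\qquad H=\Big(I+Z-\frac{pa^T}{1+f}\Big)^{-1}-I,\qquad w=\frac{(I+H)p}{1+f}.
$$
Here $H$ acts on $\theta^\perp$ and is extended by $H\theta=0$. Off $\G$ we set $H=0$, $w=0$, $G=0$ and $\Pi=P$. Then $G$ and $H$ are bounded even functions of $\theta$, and their ranges lie in $\theta^\perp$. Recall that $\Delta=Z+\theta a^T$. Expanding the inverse, we find for all $\theta$
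$$
|H|\leq C|\Delta|,\qquad|H+\Delta|\leq C(|a|+q^2),\qquad|\tr H|\leq Cq,
$$
$$
|w|\leq C|N(\theta)|,\qquad|w-N(\theta)|\leq Cq .
$$
In particular, $G=-N\theta^T+O(q)$. Now use $\E\Delta=0$, $\E N\theta^T=0$, (F3) and Lemma~\ref{moments}. They give
\begin{equation}\label{G}
\|H\|_2^2\leq\frac{C\eps}m,\qquad\|G\|_2^2\leq C\eps,\qquad\|G_2\|_2^2\leq C\rho,
\end{equation}
\begin{equation}\label{EG}
|\E G|\leq C(\|a\|_2+\rho)+\frac{\|w-N\|_2}{\sqrt m}\leq C\sqrt{\frac\rho m}.
\end{equation}
For $\theta\in\G$ and $u\perp\theta$,
\begin{equation}\label{newN}
y_\theta(u)-u=\Pi N(u)+Hu .
\end{equation}

\textbf{Proof of \eqref{two}.} On the sphere of $\theta^\perp$ the left-hand side of \eqref{newN} is orthogonal to all linear maps, and it differs from $\Pi N$ by a linear map. Hence its $L^2$ norm is at most that of $\Pi N$. With $\Gamma=\Pi^T\Pi-P=G+G^T+G^TG$ we obtain
$$
\E\,1_\G\,\eps_\theta\leq\E|\Pi N(u)|^2=\eps-\frac{\eps-v}{m-1}+\E\langle\Gamma(\theta),N(u)N(u)^T\rangle .
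$$
We estimate the last term by \eqref{decor}. Both $\|\Gamma\|_2$ and $\|NN^T\|_2$ are at most $C\sqrt\eps$. By (F2) with exponent $\frac43$, we have $\|(NN^T)_2\|_2\leq C\eps^{3/4}$. So the error in \eqref{decor} is at most $C(\eps^{5/4}/m+\eps/m^2)\leq C\omega\rho$.

The main term is at most $\eps$ times the operator norm of $\E\Gamma$. For a unit vector $e$,
$$
\E|Ge|^2\leq2\,\E|H|^2+2\,\E|w|^2\langle\theta,e\rangle^2\leq C\sqrt\eps/m .
$$
Together with \eqref{EG}, this bounds the operator norm by $C\omega/m$, and \eqref{two} follows.

\textbf{Proof of \eqref{three}.} By \eqref{newN},
$$
\langle y_\theta(u)-u,u\rangle=f(u)+X_1+X_2,\qquad X_1=\langle GN(u),u\rangle,\quad X_2=\langle Hu,u\rangle .
$$
Therefore $\E\,1_\G\,v_\theta\leq v+2\,\E f(u)X_1+2\,\E f(u)X_2+2\,\E X_1^2+2\,\E X_2^2$.

We begin with the squares. Since $X_1=\langle N(u),H^Tu\rangle-\langle N(u),\theta\rangle\langle w,u\rangle$,
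$$
\E X_1^2\leq C\,\E|H^Tu|^2+2\big(\E\langle N(u),\theta\rangle^4\ \E\langle w,u\rangle^4\big)^{1/2}\leq\frac{C\eps}{m^2}.
$$
Also $\E X_2^2\leq C\,\E(|H|^2+(\tr H)^2)/m^2\leq C\rho/m^2$.

Next, $\E f(u)X_1=\E\langle G(\theta),F(u)\rangle$ with the even function $F=f\,uN^T$. H\"older's inequality gives
$$
\|F\|_{4/3}=\|fN\|_{4/3}\leq\|f\|_2\|N\|_4\leq C\omega\sqrt v .
$$
By (F2), it follows that $\|F_2\|_2\leq C\omega\sqrt v$ and $|\E F|=\|(fN)_1\|_2/\sqrt m\leq C\omega\sqrt{v/m}$. Moreover, $\|F\|_2\leq C\sqrt v$. Now \eqref{decor}, \eqref{G} and \eqref{EG} yield
$$
|\E f(u)X_1|\leq\frac{C\omega\sqrt{\rho v}}m+\frac{C\sqrt{\eps v}}{m^2}\leq\frac{C\omega\rho}m .
$$

Finally, $\E f(u)X_2=\E\langle H(\theta),f(u)uu^T\rangle$. By \eqref{decor}, \eqref{fuu} and \eqref{G},
$$
|\E f(u)X_2|\leq\frac{C\|H\|_2\sqrt v}m\leq\frac Cm\sqrt{\frac{\eps v}m}\leq\frac v{8m}+\frac{C\eps}{m^2}.
$$
The sum of these estimates is \eqref{three}.
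\end{proof}

\begin{proposition}\label{linear}
There are absolute constants $\lambda\geq1$ and $0<\eta\leq1$ such that, for every normalised field in a body $L$ of any dimension $m$,
$$
\log D(L)\geq-\lambda(\eps+\eta mv).
$$
In particular, if $L$ is in standard position, then $\ell(L)\leq2\lambda\eps$ for its gradient field.
\end{proposition}

\begin{proof}
Put $\eta=\min(\frac12,\frac1{2C_1})$ and $Y=\eps+\eta mv$. We shall choose a large threshold $m_1$ first, and then a large $\lambda$.

Since $W(L)\geq1$, Proposition~\ref{bounded} gives $\log D(L)\geq-C_0$. So we may assume that $\lambda Y<C_0$. Then
\begin{equation}\label{small}
m\rho\leq Y/\eta\leq C_0/(\eta\lambda).
\end{equation}

Let $m\leq m_1$. The case $m=1$ is trivial. For $m\geq2$, averaging \eqref{expand} gives $D(L)\geq1-2^{m_1}\eps$ whenever $\eps\leq1$. In view of \eqref{small}, this implies the claim if $\lambda$ is large in terms of $m_1$.

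Let $m>m_1$, and assume the claim in dimension $m-1$. If $L$ contains a vector longer than $b$, then $D(L)\geq1$ by Propositions~\ref{long} and~\ref{bounded}. Otherwise Lemma~\ref{random} applies. Put $Y_\theta=\eps_\theta+\eta(m-1)v_\theta$. From \eqref{two} and \eqref{three},
$$
\E\,1_\G Y_\theta\leq Y-\frac\eps{2m}-\frac{3\eta v}4+\frac v{m-1}+C\omega\rho .
$$
By \eqref{small}, $\omega$ is as small as we wish when $m_1$ and $\lambda$ exceed suitable absolute constants. Then $\G$ has positive measure and
$$
\E\,1_\G Y_\theta\leq Y-\eta\rho/4 .
$$

For $\theta\in\G$, Lemma~\ref{step} and the induction hypothesis give $\log D(L)\geq\log\det Q(\theta)-\lambda Y_\theta$. We integrate this over $\G$ and use \eqref{one}:
$$
(\log D(L)+\lambda Y)\,\E1_\G\ \geq\ -C\rho+\frac{\lambda\eta\rho}4-\lambda Y(1-\E1_\G)\ \geq\ \Big(\frac{\lambda\eta}4-C-CC_0\Big)\rho .
$$
The right-hand side is non-negative if $\lambda$ is large, which completes the induction.

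The last claim follows from $W(L)=1$ and $v\leq\eps/m$.
\end{proof}

\section{The growth of the loss}

\begin{lemma}\label{descent}
There is $m_2$ with the following property. Let $L$ be a body of dimension $m\geq m_2$ which is not an ellipsoid, and let $\ell(L)\geq0$. Then there is a body $L'$ of dimension $m-1$ such that
$$
\ell(L')\geq\ell(L)+\max\Big(\frac{m^{-50}}{16},\ \frac{55}m\,\ell(L)\Big).
$$
\end{lemma}

\begin{proof}
Put $L$ in standard position. If $L\not\subset2B^m$, then Proposition~\ref{long} increases the loss by $\frac16$. This is enough for $m\geq330C_0$, because $\ell(L)\leq C_0$.

Let $L\subset2B^m$. We have $\delta>0$, since $L$ is not a ball. Proposition~\ref{round} then shows that $\delta\geq m^{-50}$. Apply Proposition~\ref{gain} with $\Lambda=110\lambda$, and take $L'=L_\theta$. By Lemma~\ref{step} the loss increases by at least $\max(\delta/16,\,110\lambda\eps/m)$. By Proposition~\ref{linear}, $110\lambda\eps\geq55\,\ell(L)$.
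\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Suppose that a body $L$ of dimension $n>m_2$ is not an ellipsoid and that $\ell(L)\geq0$. Lemma~\ref{descent} gives a body of dimension $n-1$ with loss at least $n^{-50}/16$. A body with positive loss is not an ellipsoid, so the lemma can be applied again in dimensions $n-1,n-2,\dots,m_2$. By Proposition~\ref{bounded}, the loss of the last body is at most $C_0$. Hence
$$
C_0\geq\frac{n^{-50}}{16}\prod_{m=m_2}^{n-1}\Big(1+\frac{55}m\Big)\geq c\,n^5 .
$$
This is impossible for large $n$.
\end{proof}

\end{document}
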